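\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,tcolorbox,parskip}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\rank}{rank}

\title{Dynamic Submodular Maximization against an Adaptive Adversary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the maximization of a monotone submodular function under a matroid or cardinality constraint of rank $k$, over a sequence of $n$ insertions and deletions. The fast algorithms known for these problems are analyzed against an \emph{oblivious} adversary, whose updates may not depend on the solutions that the algorithm reports. It has been open whether a constant approximation can be maintained with $\poly(k,\log n)$ oracle queries per update once this restriction is lifted.

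We show that it can, and with no dependence on $k$. For every matroid we maintain a $(4+\eps)$-approximation using $\poly(\log n,1/\eps)$ value and independence queries per update in the worst case. With high probability the guarantee holds at all times, even if the adversary sees every random bit as soon as it is drawn.

For a cardinality constraint the same approach gives a $(2+\eps)$-approximation. By a lower bound of Chen and Peng (STOC'22), the factor $2$ cannot be improved even against an oblivious adversary.

We start from the leveled data structure of Banihashem et al.\ (SODA'24), in which elements are filtered against randomly chosen pivots. We filter against the \emph{distribution} of the pivots instead, and we draw the pivots only when they have become too light to be worth attacking.
\end{abstract}

\section{Introduction}

A function $f:2^{\mathcal V}\to\mathbb R_{\ge0}$ is \emph{submodular} if the gain from adding an element to a set never increases as the set grows. It is \emph{monotone} if this gain is never negative. Maximizing such a function over the independent sets of a matroid, or over the sets of size at most $k$, is a standard model for summarization, coverage and allocation. In the \emph{fully dynamic} version, the available elements change through insertions and deletions, and a good solution must be ready after each update.

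For a cardinality constraint, Lattanzi et al.~\cite{LMNTZ} and Monemizadeh~\cite{Mon} obtained dynamic $(2+\eps)$-approximations, and polylogarithmic amortized query complexity is known~\cite{LMNTZ,BBG23}. For matroids, Banihashem et al.~\cite{BBG24} and D\"utting et al.~\cite{DFLNZ} obtained $(4+\eps)$-approximations with roughly $k$ and $k^2$ queries per update. A polylogarithmic bound for matroids was found recently~\cite{BGH26}.

This line of work relies on secrecy. The algorithm builds its solution from random members of large sets, and the analysis argues that the adversary is unlikely to delete these particular members. The argument breaks when updates depend on the output, for instance when a recommended item sells out because it was recommended. An adversary that keeps deleting the first pivot of the structure in~\cite{BBG24} forces a complete rebuild at every step. The loss can be inherent: for maximal independent set, adaptivity raises the update time from polylogarithmic to polynomial under standard conjectures~\cite{BBFKS}. To our knowledge, the following has not been answered, even for a cardinality constraint.

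\begin{tcolorbox}
\textbf{Open question.} Can a constant approximation for fully dynamic submodular maximization be maintained against an adaptive adversary with $\poly(k,\log n)$ queries per update?
\end{tcolorbox}

We answer it affirmatively.

\begin{tcolorbox}
\begin{theorem}[Main Theorem]\label{thm:main}
Let $f$ be a monotone submodular function and let $0<\eps\le1$. Consider at most $n$ insertions and deletions, chosen by an adversary that sees all random bits drawn so far. There are algorithms that make at most $\poly(\log n,1/\eps)$ oracle queries in every update and, with probability at least $1-1/n$, hold after every update
\begin{itemize}
\item a $(4+\eps)$-approximate solution under a matroid constraint;
\item a $(2+\eps)$-approximate solution under a cardinality constraint.
\end{itemize}
\end{theorem}
\end{tcolorbox}

Chen and Peng~\cite{CP} proved that, for constant $\eps$ and large enough $k$, a $(2-\eps)$-approximation under a cardinality constraint needs $n^{\tilde\Omega(\eps)}/k^3$ amortized queries. Adaptivity therefore does not change the best ratio attainable with polylogarithmically many queries. For matroids we match the ratio of~\cite{BBG24,DFLNZ}. Our query bounds hold for every single update, whereas the earlier bounds we know of are amortized or in expectation.

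As is usual in this area, we count oracle queries only. We do not bound the number of changes to the solution, and the degree of our polynomial is large.

\subsection{Preliminaries}

\paragraph{Submodular function.}
We assume $f(\emptyset)=0$ and write $f(e\mid X)=f(X+e)-f(X)$, which is $0$ if $e\in X$. We often use the following consequence of submodularity. If $X$ is ordered, $X_{<e}$ is the part of $X$ before $e$, and $X'\subseteq X$, then
\begin{equation}\label{eq:tele}
f(X')\ \ge\ \sum_{e\in X'}f(e\mid X_{<e}),\qquad\text{with equality for }X'=X .
\end{equation}

\paragraph{Access Model.}
The function and the matroid on $\mathcal V$ are fixed before the first update. A query returns the value of a set, or tells whether a set is independent. A queried set may contain any elements inserted so far, including deleted ones.

\paragraph{Matroid.}
Loops are ignored on arrival. We work with \emph{copies} of elements. A copy $a$ has an underlying element and a weight $w(a)>0$. The value of a set of copies is the value of its underlying elements, and copies of the same element are parallel in the matroid.

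Fix a \emph{greedy order} of the copies by non-increasing weight. For a set $X$ of copies, let $G(X)$ consist of the copies in $X$ that are not spanned by their predecessors in $X$. Let $X_{\ge z}$ be the copies in $X$ of weight at least $z$. The \emph{price} $\pi(e,X)$ is the largest $z>0$ such that $X_{\ge z}$ spans $e$, and it is $0$ if there is no such $z$.

\begin{lemma}\label{lem:matroid}
Let $a\notin X$ be a copy of $e$.
\begin{enumerate}
\item[(a)] $w(G(X+a))-w(G(X))=\max\{0,\,w(a)-\pi(e,X)\}$.
\item[(b)] $\sum_{o\in O}\pi(o,X)\le w(G(X))$ for every independent set $O$.
\item[(c)] $\pi(e,X)$ is non-decreasing in $X$, and $\pi(e,X)\le\pi(e,X_{\ge\theta})+\theta$ for all $\theta>0$.
\item[(d)] $G(X+a)\subseteq G(X)+a$, and $G(X+a)$ misses at most one member of $G(X)$.
\item[(e)] Given $G(X)$, both $\pi(e,X)$ and $G(X+a)$ can be found with $O(\log n)$ queries.
\end{enumerate}
\end{lemma}

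\begin{proof}
The set $G(X)_{\ge z}$ is a basis of $X_{\ge z}$, so $w(G(X))=\int_0^\infty\rank(X_{\ge z})\,dz$. Adding $a$ raises the integrand by one exactly when $\pi(e,X)<z\le w(a)$, which gives (a). At most $\rank(X_{\ge z})$ members of $O$ are spanned by $X_{\ge z}$, and integrating over $z$ gives (b). Part (c) is immediate from the definition. A copy spanned by its predecessors stays spanned when $a$ is added, and the rank does not drop, which gives (d).

For (e) we use binary search, as in~\cite{BBG24}. The price is the weight of the last copy in the shortest prefix of $G(X)$ that spans $e$. To obtain $G(X+a)$, remove from $G(X)+a$ the last copy of its shortest dependent prefix, if there is one.
\end{proof}

\paragraph{Dynamic Model.}
The set of present elements is initially empty, and $V_t$ denotes it after $t$ updates. The bound $n$ on the number of updates is known. An element that is inserted again is treated as a new element parallel to the old one. The adversary chooses each update knowing the whole past execution, but not the random bits that are yet to be drawn. We assume $\eps\le1/10$, and that $n$ exceeds both $1/\eps$ and a large constant. We prove the ratios $4+O(\eps)$ and $2+O(\eps)$, from which Theorem~\ref{thm:main} follows by rescaling $\eps$.

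\paragraph{Probabilistic tools.}
By Hoeffding's inequality, the average of $Q$ independent $[0,1]$-valued variables deviates from its mean by more than $\xi$ with probability at most $2e^{-2Q\xi^2}$. By the Chernoff bound, a sum of independent bits with mean at most $m$ exceeds $6m$ with probability at most $2^{-6m}$. By Harris's inequality~\cite{Harris}, $\E[gh]\ge\E[g]\,\E[h]$ whenever $g$ and $h$ are non-increasing functions of the same independent bits.

\subsection{Our contribution and overview of techniques}

The structure of Banihashem et al.~\cite{BBG24} is a nested sequence of survivor sets. Each level adds a uniformly random survivor, its pivot, to the solution. An element survives to the next level only if it is still \emph{promoting}, which roughly means that its gain is at least twice the weight of the element it would displace. Promotion is monotone, so a filtered element need not be examined again. Uniformity makes an expensive rebuild unlikely. We keep the nested survivors, the factor-two rule and the use of monotonicity, and we combine them with three building blocks.

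\paragraph{First building block: Filtering against a distribution.}
In place of a pivot we store a \emph{block}. This is a large pool of survivors of similar gain, together with a probability of sampling each of them. An element is filtered according to its expected gain and expected price with respect to a sample of all blocks. Such a verdict does not refer to any particular sample. The adversary can damage a block only by deleting a noticeable fraction of its pool, and these deletions pay for the rebuild.

An expected gain cannot be estimated from few samples, since rare large values may dominate it. We therefore truncate gains. Lemma~\ref{lem:trunc} shows that the truncated part may be ignored when the number of blocks is small.

\paragraph{Second building block: Freezing light blocks.}
Turning a fresh sample into an independent set takes about $k$ independence queries, which we cannot afford in every update. Reusing an old sample is unsafe, because the adversary knows it.

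We resolve this by drawing the blocks in order of increasing weight. A level that handles about $s$ elements \emph{freezes} the blocks whose weight is well below $1/s$ times the optimum. It draws them once in each of polylogarithmically many \emph{worlds}. The adversary learns these draws, but the $O(s)$ updates it gets before they are redrawn remove little value. The blocks that remain unfrozen are heavy, so their samples are small enough to be processed at this level.

Later levels filter against a random world together with the unfrozen blocks. The adversary thus gains nothing by tailoring its insertions to the worlds. Earlier verdicts remain valid because freezing preserves expectations up to a small error.

\paragraph{Third building block: Updates in the background.}
A level with $s$ survivors tolerates $s/\poly(\log n,1/\eps)$ updates. Every level can therefore be rebuilt continuously from the last finished version of the level above it. This gives a worst-case bound, in the manner of Overmars and van Leeuwen~\cite{OvL}.

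\subsection{Related Work}

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
constraint & adversary & approx. & queries per update (constant $\eps$) & ref.\\
\hline
cardinality & oblivious & $2+\eps$ & $\tilde O(k^2)$, expected amortized & \cite{Mon}\\
cardinality & oblivious & $2+\eps$ & polylog, expected amortized & \cite{LMNTZ,BBG23}\\
cardinality & adaptive & $2+\eps$ & polylog, worst case & this paper\\
\hline
matroid & oblivious & $4+\eps$ & $\tilde O(k^2)$, expected amortized & \cite{DFLNZ}\\
matroid & oblivious & $4+\eps$ & $\tilde O(k)$, expected & \cite{BBG24}\\
matroid & adaptive & $4+\eps$ & polylog, worst case & this paper\\
\hline
\end{tabular}
\caption{Fully dynamic monotone submodular maximization. See also~\cite{BGH26}.}
\end{table}

\paragraph{Known dynamic algorithms.}
The closest works are~\cite{BBG24} and the polylogarithmic algorithms~\cite{LMNTZ,BBG23,BGH26}. Sampling from a largest class of elements with similar gain, and rebuilding after a fraction of that class is deleted, are ideas from~\cite{LMNTZ,BBG23}. The deletion-robust algorithm of Mirzasoleiman, Karbasi and Krause~\cite{MKK} handles arbitrary deletions, but its cost grows with their total number. A separate line of work bounds the number of changes to the solution~\cite{DFLNSZ}. For dynamic matching, Wajc~\cite{Wajc} handled adaptive adversaries by maintaining a fractional solution and rounding it with fresh randomness. Our first building block follows that principle.

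\paragraph{Known streaming and parallel algorithms.}
The factor-two exchange rule and the accounting behind the ratio $4$ are due to Chakrabarti and Kale~\cite{CK}; see also~\cite{CGQ}. Feldman et al.~\cite{FLNSZ} obtain a better streaming ratio with fractional solutions. Filtering by the expected gain over a random set is familiar from parallel algorithms~\cite{BS,EN}. Our use of Harris's inequality follows the analysis of monotone contention resolution schemes by Chekuri, Vondr\'ak and Zenklusen~\cite{CVZ}.

\section{Dynamic algorithm for submodular matroid maximization}\label{sec:alg}

We first assume that $f$ takes values in $[0,1]$, and we allow an additive error of $O(\eps)$. The assumption is removed at the end of this section.

\paragraph{Parameters.}
There are $L=\lceil\log_2n\rceil+1$ levels, and level $i$ has capacity $s_i=2^{L-i}$. Thus $s_1\ge n$ and $s_L=1$. For sufficiently large constants $C$ and $C'$, set
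\begin{align*}
\Lambda&=\lceil C\eps^{-1}\ln n\rceil, & B&=\lceil 3L\Lambda^2/\eps\rceil, & \eta&=\eps/B, & \delta&=\eps\eta/(4BL),\\
\gamma&=\eps/(4\Lambda), & \xi&=\eps\eta/(L+1)^2, & Q&=\lceil C'\xi^{-2}\ln n\rceil, & J&=\lceil n/(\eps\eta)\rceil .
\end{align*}
The weight threshold of level $i$ is $\theta_i=\delta/s_i$, which increases with $i$. A \emph{label} is a number $(1+\eps)^{-j}$ with $j\ge0$ an integer. Since $1/\theta_1=O(C^4n^{O(1)})$, we can fix $C$ so that at most $\Lambda$ labels are at least $\theta_1$.

\paragraph{Blocks and states.}
A \emph{block} $b$ has a pool $P_b$ of elements, a label $w_b$ as its weight, and a probability $q_b$. It owns a copy $(b,e)$ of weight $w_b$ for each $e\in P_b$. Its \emph{mass} is $\mu_b=q_b|P_b|$. To \emph{draw} $b$ is to keep each of its copies independently with probability $q_b$. A \emph{state} consists of:
\begin{itemize}
\item a list of blocks, each either \emph{fluid} or \emph{frozen};
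\item $Q$ \emph{worlds}, where world $\omega$ stores a set $T^\omega$ made of one draw of every frozen block, together with $G(T^\omega)$;
\item a set $R$ of \emph{survivors}, each carrying a label;
\item a time stamp.
\end{itemize}
The \emph{creation order} lists copies block by block, in a fixed order inside each block. It breaks ties in the greedy order. We write $T_{<a}$ for the copies of $T$ that precede $a$ in the creation order.

A \emph{sample} $T$ of a state $\sigma$ is the union of $T^\omega$, for a uniformly random $\omega$, and a set $T^{\rm fl}$ of independent draws of all fluid blocks. We write $\E_\sigma$ for the expectation over $T$.

\paragraph{Promoting Elements.}
For an element $e$ and a number $w>0$, define
\[
\varphi_\sigma(e,w)=\E_\sigma\min\Big\{\frac{f(e\mid T)}{w},\ \frac1\eta\Big\},
\qquad
\psi_\sigma(e,w)=\E_\sigma\min\Big\{\frac{\pi(e,T^{\rm fl})}{w},\ 1\Big\}.
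\]

\begin{tcolorbox}
\begin{definition}[Promoting elements]\label{def:promote}
Let $e$ have label $w$. Let $\hat\varphi$ and $\hat\psi$ be the empirical versions of $\varphi_\sigma(e,w)$ and $\psi_\sigma(e,w)$ over $Q$ fresh samples of $\sigma$. The \emph{verdict} on $e$ is
\begin{itemize}
\item \emph{low}, if $\hat\varphi<1$;
\item \emph{blocked}, if $\hat\varphi\ge1$ and $\hat\psi>1/2$;
\item \emph{promoting}, otherwise.
\end{itemize}
\end{definition}
\end{tcolorbox}

Algorithm~\ref{alg:level} builds one level. We call an execution of \textsc{ConstructLevel} a \emph{job}, and an iteration of its outer loop a \emph{round}. A job works on a private copy of its input state and ignores all updates after its time stamp. In particular, deleted elements are never removed from pools or worlds.

\begin{algorithm}[ht]
\caption{Leveling}\label{alg:level}
\begin{algorithmic}[1]
\Function{ConstructLevel}{$i,\sigma,t$}
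\State Add to $R$, with label $1$, all elements inserted after the stamp of $\sigma$
\State $R\gets R\cap V_t$, and set the stamp to $t$
\State Discard from $R$ as \emph{light} every element with label below $\theta_i$
\State \Call{Freeze}{$\sigma,\theta_i$}
\While{$|R|\ge s_i$}
  \State Let $w$ be a most frequent label in $R$, and $P$ the survivors with label $w$
  \State $lo\gets0$, $hi\gets J$; the verdicts at index $J$ are all \emph{low}
  \While{$hi-lo>1$}
    \State $j\gets\lfloor(lo+hi)/2\rfloor$; get the verdicts at index $j$ from \Call{Trial}{$\sigma,P,w,j/J$}
    \State \textbf{if} at least $\eps|P|$ of them are not promoting \textbf{then} $hi\gets j$ \textbf{else} $lo\gets j$
  \EndWhile
  \If{$lo>0$}
    \State Append the fluid block $b=(P,w,lo/J)$ to $\sigma$
    \State Call the copy $(b,e)$ \emph{certified} if $e$ is promoting at index $lo$
  \EndIf
  \State Discard as \emph{blocked} every element that is blocked at index $hi$
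  \State Give the label $w/(1+\eps)$ to every element that is low at index $hi$
  \State Discard as \emph{light} every survivor with label below $\theta_i$
\EndWhile
\State \Return $\sigma$
\EndFunction
\Statex
\Function{Trial}{$\sigma,P,w,q$}
\State Take $Q$ samples of the state $\sigma$ with the fluid block $(P,w,q)$ appended
\State \Return the verdicts of Definition~\ref{def:promote} for all $e\in P$
\EndFunction
\Statex
\Function{Freeze}{$\sigma,\theta$}
\For{every fluid block $b$ with $w_b<\theta$}
  \State In each world $\omega$, draw $b$ independently, add the copies to $T^\omega$, and update $G(T^\omega)$
  \State Mark $b$ as frozen
\EndFor
\EndFunction
\end{algorithmic}
\end{algorithm}

\paragraph{Handling updates.}
Every level has a \emph{published} state, initially the empty state with stamp $0$. A dummy level $0$ keeps this state forever. Let $d_i=\lfloor\gamma s_i\rfloor$. A job of level $i$ is spread over exactly $\max\{1,d_i\}$ updates, and each of them receives an equal share of the query bound of Lemma~\ref{lem:queries}. Algorithm~\ref{alg:update} treats insertions and deletions alike.

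\begin{algorithm}[ht]
\caption{Processing update number $t$}\label{alg:update}
\begin{algorithmic}[1]
\For{$i\gets1$ \textbf{to} $L$}
  \If{level $i$ has no running job}
    \State Start \Call{ConstructLevel}{$i,\sigma,t$} on the state $\sigma$ published by level $i-1$
  \EndIf
  \State Run the job for one share; if this is its last update, publish its result at level $i$
\EndFor
\State Let $\sigma$ be a copy of the state published by level $L$, and call \Call{Freeze}{$\sigma,\infty$}
\State For each $\omega$, let $S^\omega$ be the elements of $V_t$ that have a copy in $G(T^\omega)$
\State \Return a set $S^\omega$ of maximum value
\end{algorithmic}
\end{algorithm}

We regard the last call of \textsc{Freeze} as level $L+1$, with stamp $t$ and $s_{L+1}=1$. To make the query bound unconditional we add a \emph{size cap}. Suppose that at level $i$ a sample in \textsc{Trial} has more than $30s_i/\delta$ fluid copies, or a call of \textsc{Freeze} draws more than that many copies for one world. Then the algorithm gives up and reports $\emptyset$ from then on.

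\paragraph{Relaxing the assumption on $f$.}
We use parallel guesses, as in~\cite{LMNTZ,BBG24}. For each integer power $\Gamma$ of $1+\eps$ we run an instance on $f_\Gamma=\min\{f/\Gamma,1\}$, which is monotone and submodular. The instance receives only the updates of elements with $\eps\Gamma/n\le f(e)\le\Gamma$, and it measures time by its own updates. Each update reaches $O(\eps^{-1}\log n)$ instances. We report the best of the instances' current solutions, whose values are stored.

Let $OPT>0$ be the current optimum, and take $\Gamma\in[OPT,(1+\eps)OPT]$. This instance lacks only elements of value below $\eps\Gamma/n$. Its optimum with respect to $f_\Gamma$ is therefore at least $1/(1+\eps)-\eps\ge1-2\eps$. If its solution has $f_\Gamma$-value at least $1/\alpha-O(\eps)$ for a constant $\alpha$, then the reported set is an $(\alpha+O(\eps))$-approximation.

\section{Analysis of dynamic algorithm for submodular matroid}\label{sec:analysis}

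Consider any state that occurs during the execution. It was derived by a job from a state published one level above, that state was derived by another job, and so on. The \emph{history} of the state is the sequence of steps of these jobs, starting from the empty state. We write $t_i$ for the stamp of the level-$i$ job in the history. If the chain reaches an initial published state, the jobs of that level and of those above it are regarded as empty, with stamp $0$. An element that has left $R$ keeps its last label. For a state we put
\[
W=\sum_b w_b\,\mu_b .
\]

We need two more random variables. The \emph{score} of a copy $a=(b,e)$ is
\[
y_a(T)=\min\{f(e\mid T_{<a}),\ w_b/\eta\}.
\]
Consider the call of \textsc{Freeze} at level $i$ of a history. Let $\B_i$ be the blocks that exist at that moment, and let $T|\B_i$ be the part of $T$ owned by them. A copy $(b,e)$ is \emph{good at level $i$} if it is certified, this call freezes $b$, and $e\in V_{t_i}$. Define
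\[
Y_i(T)=\sum_{\substack{a\text{ good at level }i\\ a\in G(T|\B_i)}} y_a(T).
\]
This function is determined before the call is made and depends only on $T|\B_i$. By~\eqref{eq:tele} it takes values in $[0,1]$.

The analysis has four steps.

\paragraph{Step 1: Analysis of binary search.}
Each round ends at a probability where most of the pool is still promoting, but a noticeable part of it is not.

\paragraph{Step 2: Maintaining invariants.}
We prove the invariants below. The level invariants always hold. The sample invariants hold unless a failure occurs, and no adversary can make a failure likely.

\begin{tcolorbox}
\textbf{Level invariants.}
\begin{itemize}
\item \textbf{Size.} A job of level $i$ handles at most $3s_i$ survivors, and its pools have size between $s_i/\Lambda$ and $3s_i$. A history has at most $B$ blocks.
\item \textbf{Frozen.} In a job of level $i$, after the call of \textsc{Freeze}, a block is frozen exactly if its weight is below $\theta_i$.
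\item \textbf{Age.} In the history of the output at time $t$, we have $t_L=t$ and $t-t_i\le4\gamma s_i$.
\end{itemize}
\textbf{Sample invariants.}
\begin{itemize}
\item \textbf{Label.} Every element with label $w$ has $\varphi_\sigma(e,(1+\eps)w)\le1+3\eps$.
\item \textbf{Score.} Every certified copy $a$ has $\E_\sigma y_a\ge(1-2\eps)w(a)$.
\item \textbf{Value.} $W\le2$ and $\E_\sigma f(T)\le W+13\eps$.
\end{itemize}
\end{tcolorbox}

\paragraph{Step 3: Query complexity.}
A job of level $i$ costs $s_i\cdot\poly(\log n,1/\eps)$ queries.

\paragraph{Step 4: Approximation guarantee.}
We compare both the optimum and the output with the expected weight of the greedy basis of an ideal sample.

\begin{definition}[Failure]\label{def:fail}
A call of \textsc{Freeze} at level $i$ \emph{tracks} the following $[0,1]$-valued functions of $T$:
\begin{itemize}
\item $f(T)$ and $Y_1(T),\dots,Y_i(T)$;
\item $\eta\, y_a(T)/w(a)$, for every existing copy $a$;
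\item $\min\{\eta f(e\mid T)/w,\,1\}$, for every element $e$ inserted by time $t_i$ and every label $w\ge\theta_1$.
\end{itemize}
A \emph{failure} occurs if a call of \textsc{Freeze} changes the expectation of a tracked function by more than $\xi$, if an empirical mean in \textsc{Trial} is off by more than $\eps$, or if the size cap is exceeded.
\end{definition}

The algorithm never evaluates the tracked functions for this purpose. They serve only in the analysis.

\subsection{Monotone property and binary search argument}

Appending a block, or raising its probability, enlarges the sample under the natural coupling. By submodularity and Lemma~\ref{lem:matroid}(c), this can only decrease $\varphi$ and only increase $\psi$. It does not affect functions that depend only on earlier blocks. We refer to these facts as the \emph{monotone property}.

\begin{lemma}\label{lem:search}
Let $\sigma$ be the state at the end of a round with pool $P$ and label $w$. At least $\eps|P|$ elements are low or blocked at index $hi$. If a block was appended, at least $(1-\eps)|P|$ of its copies are certified. If the round has no failure, then:
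\begin{enumerate}
\item[(a)] an element that is low at index $hi$ has $\varphi_\sigma(e,w)\le1+2\eps$;
\item[(b)] an element that is blocked at index $hi$ has $\psi_\sigma(e,w)\ge1/2-2\eps$;
\item[(c)] the element of a certified copy has $\varphi_\sigma(e,w)\ge1-\eps$ and $\psi_\sigma(e,w)\le1/2+\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two counts are invariants of the binary search. The verdicts at index $J$ are accurate, since a block of probability $1$ makes $f(e\mid T)=0$ for all $e\in P$. The trial at index $lo$ samples from $\sigma$ itself, which gives (c).

At the end of the search, $hi=lo+1$. The samples at these two indices can be coupled so that they differ with probability at most $|P|/J\le\eps\eta$. So $\varphi$ and $\psi$ differ by at most $\eps$ between the two indices. Adding the estimation error gives (a) and (b).
\end{proof}

The next lemma justifies the truncation in $\varphi$.

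\begin{lemma}\label{lem:trunc}
Let $T$ be a random set and $X$ a fixed set. Suppose that each $e\in X$ has a number $u_e>0$ with $\E\min\{f(e\mid T)/u_e,\,1/\eta\}\le\kappa$. Then
\[
\E f(X\cup T)\le\E f(T)+\kappa\sum_{e\in X}u_e+\kappa\eta .
\]
\end{lemma}

\begin{proof}
Let $X'=\{e\in X: f(e\mid T)\le u_e/\eta\}$. By submodularity,
\[
f(X\cup T)\le f(X'\cup T)+f(X)-f(X')\le f(T)+\sum_{e\in X'}f(e\mid T)+\big(f(X)-f(X')\big).
\]
The sum has expectation at most $\kappa\sum_e u_e$. By Markov's inequality, each $e\in X$ lies outside $X'$ with probability at most $\kappa\eta$. Order $X$ arbitrarily. By~\eqref{eq:tele}, $f(X)-f(X')\le\sum_{e\in X\setminus X'}f(e\mid X_{<e})$, and the right side has expectation at most $\kappa\eta f(X)\le\kappa\eta$.
\end{proof}

\subsection{Correctness of invariants along a history}

\begin{lemma}\label{lem:levelinv}
The level invariants hold, and every job has at most $3\Lambda^2/\eps$ rounds.
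\end{lemma}

\begin{proof}
Whenever the state published by level $i$ is read, its stamp is at most $2d_i$ updates old. In particular it is current if $d_i=0$. Since $d_L=0$, we get $t_L=t$ and $t-t_i\le\sum_{j\ge i}2d_j\le4\gamma s_i$. This is the age invariant.

A job of level $1$ has at most $n\le s_1$ survivors. A job of level $i>1$ inherits fewer than $s_{i-1}$ survivors and adds at most $2d_{i-1}$, so it has at most $3s_i$. During a round there are at least $s_i$ survivors and at most $\Lambda$ distinct labels. Hence $|P|\ge s_i/\Lambda$.

By Lemma~\ref{lem:search}, every round demotes or discards at least $\eps s_i/\Lambda$ elements. This happens to an element at most $\Lambda$ times. So a job has at most $3\Lambda^2/\eps$ rounds, and a history has at most $B$ blocks.

Finally, $\theta_i$ increases with $i$, and blocks created at level $i$ have weight at least $\theta_i$. This gives the frozen invariant.
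\end{proof}

\begin{lemma}\label{lem:sampleinv}
The sample invariants hold in every state whose history contains no failure.
\end{lemma}

\begin{proof}
A history has at most $L+1$ calls of \textsc{Freeze}. Together they move the expectation of a tracked function by at most $(L+1)\xi=\eps\eta/(L+1)$.

\textbf{Label invariant.} For the label $1$ the bound follows from $f\le1$. When the label of $e$ drops from $w$ to $w/(1+\eps)$, Lemma~\ref{lem:search}(a) gives $\varphi(e,w)\le1+2\eps$. Later blocks do not increase this quantity, by the monotone property. Later calls of \textsc{Freeze} track $\eta\,\varphi(e,w)$, so they increase $\varphi(e,w)$ by at most $\eps$ in total.

\textbf{Score invariant.} Let $a=(b,e)$ be certified. We have $f(e\mid T_{<a})\ge f(e\mid T)$. So Lemma~\ref{lem:search}(c) gives $\E y_a\ge(1-\eps)w_b$ right after $b$ is appended. Later blocks do not affect $y_a$, and later calls of \textsc{Freeze} change $\E y_a$ by at most $\eps w_b$.

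\textbf{Value invariant.} Consider the step that appends a block $b$. The presence of a copy $a=(b,e)$ is independent of $T_{<a}$. So the step increases $\E f(T)$ by
\[
\sum_{a=(b,e)}q_b\,\E f(e\mid T_{<a})\ \ge\ q_b\cdot(1-\eps)|P_b|\cdot(1-\eps)w_b\ \ge\ (1-2\eps)w_b\mu_b ,
\]
where we counted only certified copies. Summing over the history and allowing for freezing gives $1\ge\E f(T)\ge(1-2\eps)W-\eps$. Hence $W\le2$.

For the upper bound, condition on the draw $X$ of $b$, which is independent of the sample of the previous state. All elements of $P_b$ have label $w_b$ in that state. So Lemma~\ref{lem:trunc} applies with $u_e=(1+\eps)w_b$ and $\kappa=1+3\eps$. Averaging over $X$, the step increases $\E f(T)$ by at most $(1+5\eps)w_b\mu_b+2\eta$. Therefore
\[
\E f(T)\le(1+5\eps)W+2\eta B+\eps\le W+13\eps .\qedhere
\]
\end{proof}

\subsection{Correctness of invariants under adaptive updates}

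This is the only place where the adversary's knowledge matters.

\begin{lemma}\label{lem:nofail}
Against any adversary, with probability at least $1-1/n$ no failure occurs in any instance.
\end{lemma}

\begin{proof}
Call an execution of \textsc{Trial} or \textsc{Freeze} an \emph{experiment}. Its input and its tracked functions are fixed when it starts, and later updates do not alter them. We may therefore imagine that all its random bits are drawn, and shown to the adversary, at its start. The experiments then form a sequence, and each uses bits that are independent of the past. Condition on the past of one experiment, and assume that no failure has occurred so far.

In a trial, each estimate is an average of $Q$ independent variables in $[0,1/\eta]$. Since $\xi\le\eps\eta$, it is off by more than $\eps$ with probability at most $2e^{-2Q\xi^2}\le2n^{-2C'}$.

In a call of \textsc{Freeze}, let $h$ be a tracked function. Let $Z_\omega$ be the expectation of $h(T)$ given world $\omega$ after the call, taken over the blocks that remain fluid. The variables $Z_\omega\in[0,1]$ are independent. Their average is the new expectation of $h$, and the mean of this average is the old expectation. So the two differ by more than $\xi$ with probability at most $2n^{-2C'}$.

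It remains to consider the size cap at level $i$. In a trial, all fluid blocks have weight at least $\theta_i$. Apart from the trial block, which has at most $3s_i$ copies, their total mass is at most $W/\theta_i\le2s_i/\delta$. In a call of \textsc{Freeze} with $i>1$, the fluid blocks have total mass at most $W/\theta_{i-1}\le4s_i/\delta$. For $i=1$ there are no blocks. In all cases the expected number of copies is at most $5s_i/\delta$. A given sample or world thus exceeds the cap with probability at most $2^{-30/\delta}=n^{-\omega(1)}$.

Over all instances there are at most $n^{c}$ estimates and tracked functions, for an absolute constant $c$, and at most $Qn^{c}$ samples and worlds. A union bound finishes the proof if $C'$ is large enough.
\end{proof}

\subsection{Application of Level Invariants: Query complexity}

\begin{lemma}\label{lem:queries}
A job of level $i$ makes $O(s_i(\eps^{-1}\log n)^{21})$ queries. An update costs $O((\eps^{-1}\log n)^{24})$ queries over all instances.
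\end{lemma}

\begin{proof}
Consider one sample $T$ of a trial. The gains of all $e\in P$ take $|P|+1$ value queries, whatever the size of $T$. Computing $G(T^{\rm fl})$ takes one independence query per fluid copy, hence at most $30s_i/\delta$. Each price then takes $O(\log n)$ queries by Lemma~\ref{lem:matroid}(e). So a trial costs $O(Qs_i/\delta)$ queries.

A job has $O(\Lambda^2/\eps)$ rounds with $O(\log n)$ trials each. Its call of \textsc{Freeze} costs $O(Q(s_i/\delta)\log n)$ queries, again by Lemma~\ref{lem:matroid}(e). Since $Q=O(\eps^{-10}\log^{11}n)$ and $1/\delta=O(\eps^{-8}\log^7n)$, the first bound follows.

A job is spread over $\max\{1,d_i\}\ge\gamma s_i/2$ updates, and $1/\gamma=O(\eps^{-2}\log n)$. We multiply by $L$ levels and by $O(\eps^{-1}\log n)$ instances. The output step costs no more than a job of level $L$.
\end{proof}

\subsection{Application of Sample Invariants: Approximation guarantee}

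\begin{theorem}\label{thm:approx}
Suppose that no failure occurs. Let $S$ be the output of Algorithm~\ref{alg:update} at time $t$. Then $S$ is an independent subset of $V_t$, and $f(O)\le4f(S)+O(\eps)$ for every independent $O\subseteq V_t$.
\end{theorem}

Feasibility is clear from the construction. For the value, let $\sigma$ be the final state, in which all blocks are frozen, and fix its history. Let $T^\circ$ consist of a new independent draw of \emph{every} block of this history, ignoring the worlds. Put
\[
\Psi=\E\,w(G(T^\circ)),\qquad\text{so that}\qquad\Psi\le W\le2 .
\]
We show that $W\le2\Psi+O(\eps)$, that $f(O)\le W+2\Psi+O(\eps)$, and that $f(S)\ge\Psi-O(\eps)$. Theorem~\ref{thm:approx} follows from these three bounds.

\begin{lemma}\label{lem:W}
$W\le2\Psi+8\eps$.
\end{lemma}

\begin{proof}
Add the copies to $T^\circ$ in creation order. By Lemma~\ref{lem:matroid}(a),
\[
\Psi=\sum_{a=(b,e)}q_b\Big(w_b-\E\min\{\pi(e,T^\circ_{<a}),\,w_b\}\Big),
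\]
and every term is nonnegative.

Let $a=(b,e)$ be certified, with $b$ created at level $i$. Right after $b$ was appended, the fluid blocks were exactly the existing blocks of weight at least $\theta_i$. Their draws have the same joint distribution in $T^{\rm fl}$ as in $T^\circ$. So Lemmas~\ref{lem:matroid}(c) and~\ref{lem:search}(c) give
\[
\E\min\{\pi(e,T^\circ_{<a}),\,w_b\}\le(1/2+\eps)w_b+\theta_i .
\]
Block $b$ therefore contributes at least $(1-\eps)(1/2-\eps)w_b\mu_b-\theta_i|P_b|$. By the size invariant, $\theta_i|P_b|\le3\delta$. Hence $\Psi\ge W/2-\tfrac32\eps W-3\delta B\ge W/2-4\eps$.
\end{proof}

\begin{lemma}\label{lem:O}
$f(O)\le W+2\Psi+O(\eps)$ for every independent $O\subseteq V_t$.
\end{lemma}

\begin{proof}
Level $L$ has stamp $t$ and leaves no survivors. So every $e\in V_t$ entered $R$ at some level of the history and was later discarded, either as light or as blocked. Let $w_e$ be its last label.

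At level $i$, at most $3s_i$ elements are discarded as light, each with label below $\theta_i$. All light labels thus sum to at most $3\delta L\le\eps$.

If $e$ was discarded as blocked, Lemma~\ref{lem:search}(b) and the monotonicity of prices give $\E\,\pi(e,T^\circ)\ge(1/2-2\eps)w_e$. By Lemma~\ref{lem:matroid}(b), the blocked labels in $O$ sum to at most $\Psi/(1/2-2\eps)$. Altogether, $\sum_{e\in O}w_e\le2\Psi+O(\eps)$.

By the label invariant, Lemma~\ref{lem:trunc} applies to $X=O$ and the sample of $\sigma$, with $u_e=(1+\eps)w_e$ and $\kappa=1+3\eps$. With the value invariant we obtain
\[
f(O)\le\E_\sigma f(O\cup T)\le W+13\eps+(1+5\eps)\sum_{e\in O}w_e+2\eta\le W+2\Psi+O(\eps).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:S}
$f(S)\ge\Psi-O(\eps)$.
\end{lemma}

We split the proof into three claims. For a copy $a$, let $p_a=\Pr[a\in G(T^\circ)]$, so that $\Psi=\sum_aw(a)p_a$. Let $\sigma_i^-$ be the state just before the call of \textsc{Freeze} at level $i\in\{1,\dots,L+1\}$. Every block is frozen by exactly one of these calls.

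\begin{claim}\label{cl:harris}
$\E_{\sigma_i^-}Y_i\ge(1-2\eps)\sum_{a\text{ good at level }i}w(a)p_a$.
\end{claim}

\begin{proof}
Fix a copy $a=(b,e)$ that is good at level $i$. Let $A$ be the indicator that $e$ is not spanned by the copies of $T$ that precede $a$ in the greedy order. In $\sigma_i^-$ we have $T=T|\B_i$. The contribution of $a$ to $Y_i$ is thus $\mathbf 1[a\in T]\cdot A\cdot y_a$. The block $b$ is fluid, so the first factor has mean $q_b$ and is independent of the other two.

By the frozen invariant, every frozen block of $\sigma_i^-$ is strictly lighter than $b$. So $A$ does not depend on the world. For each fixed world, both $A$ and $y_a$ are non-increasing functions of the independent bits that describe the fluid draws. Harris's inequality gives $\E[Ay_a\mid\omega]\ge\E[A]\,\E[y_a\mid\omega]$. Averaging over $\omega$ and using the score invariant, we get $\E[Ay_a]\ge(1-2\eps)w(a)\,\E[A]$.

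Finally, $A$ depends only on fluid blocks, so $q_b\,\E[A]=\Pr[a\in G(T^\circ|\B_i)]$. By Lemma~\ref{lem:matroid}(d), this is at least $p_a$.
\end{proof}

\begin{claim}\label{cl:good}
The copies that are not good at any level contribute at most $2\eps W$ to $\Psi$.
\end{claim}

\begin{proof}
Let $b$ be created at level $j$. A copy of $b$ that is not good is either uncertified, or its element was deleted between times $t_j$ and $t$. There are at most $\eps|P_b|$ copies of the first kind. By the age and size invariants, there are at most $4\gamma s_j=\eps s_j/\Lambda\le\eps|P_b|$ of the second kind. Each contributes at most $w_bq_b$.
\end{proof}

\begin{claim}\label{cl:world}
Every world of $\sigma$ satisfies $f(S^\omega)\ge\sum_{i=1}^{L+1}Y_i(T^\omega)-\eps$.
\end{claim}

\begin{proof}
Write $T=T^\omega$. By~\eqref{eq:tele}, $f(S^\omega)$ is at least the total score of those copies in $G(T)$ whose elements lie in $V_t$. A copy $a$ that is counted in $Y_i(T)$ can be missing from this total for two reasons.

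First, $a$ may lie in $G(T|\B_i)$ but not in $G(T)$. The blocks outside $\B_i$ were created at levels $i,\dots,L$, so they have at most $3Bs_i$ copies. By Lemma~\ref{lem:matroid}(d), this case arises at most $3Bs_i$ times.

Second, the element of $a$ may have been deleted after time $t_i$. There are at most $4\gamma s_i\le s_i$ such elements, and each has at most one copy in $G(T|\B_i)$.

Neither case arises for $i=L+1$. For $i\le L$, the copy $a$ was frozen at level $i$, so $y_a\le\theta_i/\eta$. The total loss is at most $\sum_{i\le L}4Bs_i\theta_i/\eta=4BL\delta/\eta=\eps$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:S}]
Blocks appended after $\sigma_i^-$ do not affect $Y_i$, and every call of \textsc{Freeze} from level $i$ on tracks it. Hence $\E_\sigma Y_i\ge\E_{\sigma_i^-}Y_i-(L+1)\xi$. The sample of $\sigma$ is a uniformly random world, and $S$ is the best of the sets $S^\omega$. The three claims give
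\[
f(S)\ \ge\ \sum_{i=1}^{L+1}\E_\sigma Y_i-\eps\ \ge\ (1-2\eps)(\Psi-2\eps W)-(L+1)^2\xi-\eps\ \ge\ \Psi-O(\eps).\qedhere
\]
\end{proof}

Lemmas~\ref{lem:W},~\ref{lem:O} and~\ref{lem:S} prove Theorem~\ref{thm:approx}. For the guess $\Gamma\in[OPT,(1+\eps)OPT]$, that theorem gives $f_\Gamma(S)\ge1/4-O(\eps)$. Together with Lemmas~\ref{lem:nofail} and~\ref{lem:queries}, this proves the first part of Theorem~\ref{thm:main}.

\section{Dynamic algorithm for submodular maximization under cardinality constraint}\label{sec:card}

Under a cardinality constraint $k\le n$, feasibility can be checked without queries. We need neither prices nor worlds. We use the following form of randomized pipage rounding~\cite{CCPV}.

\begin{lemma}\label{lem:pipage}
Let $z\in[0,1]^X$ satisfy $\sum_az_a\le k$. Let $T$ contain each $a\in X$ independently with probability $z_a$. Without any oracle query, one can sample a set $S\subseteq X$ with $|S|\le k$ and $\E f(S)\ge\E f(T)$.
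\end{lemma}

\begin{proof}
By submodularity, $\E f(T)$ is a convex function of $z$ along any line that raises one coordinate and lowers another at the same rate. While two coordinates are fractional, take a mean-zero random step along their line that makes one of them integral. If one fractional coordinate remains, round it at random with the same mean. The resulting size is at most $\lceil\sum_az_a\rceil\le k$.
\end{proof}

We change the algorithm of Section~\ref{sec:alg} as follows.
\begin{enumerate}
\item \textsc{Freeze} is never called, there is no size cap, and no verdict is \emph{blocked}.
\item At every level, an element is discarded as light when its label is below $\tau=1/(2k)$.
\item If appending a block would bring the total mass to $k$ or more, we lower its probability so that the total mass is exactly $k$. We then declare the state \emph{full}, empty $R$ and end the job. A job that receives a full state only renews its stamp.
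\item To produce the output, we take the state published by level $L$. We set $z_{(b,e)}=q_b$ for all copies with $e\in V_t$, apply Lemma~\ref{lem:pipage} independently $Q$ times, and return the best set.
\end{enumerate}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:main}]
Since $\tau\ge\theta_1$, at most $\Lambda$ labels are in use. Lowering the probability of a block preserves the bound $\varphi\ge1-\eps$ for its certified copies, by the monotone property. So the size, age, label, score and value invariants hold with the same proofs. The query bound also carries over, since a trial now costs only $Q(|P|+1)$ queries.

A failure now means an inaccurate estimate in a trial, or an output step in which the average value of the $Q$ rounded sets is more than $\eps$ below its mean. Hoeffding's inequality bounds both events as in Lemma~\ref{lem:nofail}. Assume that no failure occurs, and consider the instance with $\Gamma\in[OPT,(1+\eps)OPT]$.

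We first show that $W\ge1/2-O(\eps)$. If the state is full, then $W\ge\tau k=1/2$. Otherwise every present element was discarded with a label below $\tau$. Let $O$ be an optimal solution of the instance. Lemma~\ref{lem:trunc} and the label and value invariants give
\[
1-2\eps\ \le\ f_\Gamma(O)\ \le\ W+13\eps+(1+5\eps)k\tau+2\eta\ \le\ W+\tfrac12+O(\eps).
\]

Next, let $T^+$ be the part of the sample $T$ whose elements lie in $V_t$. As in Claim~\ref{cl:good}, all but $2\eps|P_b|$ copies of each block $b$ are certified and have their element in $V_t$. By~\eqref{eq:tele} and the score invariant,
\[
\E f_\Gamma(T^+)\ \ge\sum_{(b,e):\,e\in V_t}q_b\,\E\,y_{(b,e)}\ \ge\ (1-2\eps)^2\,W\ \ge\ \tfrac12-O(\eps).
\]
By Lemma~\ref{lem:pipage}, the returned set has at most $k$ elements and $f_\Gamma$-value at least $1/2-O(\eps)$. It is therefore a $(2+O(\eps))$-approximation.
\end{proof}

\end{document}
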